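\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{ques}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sK}{\mathcal K}
\newcommand{\scrF}{\mathscr F}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\ue}{\underline e}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}

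\title{A quantum splitting principle in all genera and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y\to X$ be a bundle with smooth projective fiber $F$ and connected linear structure group. We characterize the fibers for which the genus-$g$ Gromov--Witten theory of $X$ always embeds into that of $Y$. For projective spaces the embedding exists in every genus and is given by a closed formula. Conversely, if $F$ has semisimple quantum cohomology, we compute the theory of $Y$ from that of $X$ in all genera. As an application we settle the role of the Brauer class for fibrations in projective spaces.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The classical splitting principle rests on the identity $\pi_*h^{r-1}=1$ for a projective bundle $\pi:\Pp(V)\to X$ with $V$ of rank $r$. It turns any integral over $X$ into an integral over $\Pp(V)$. Fan \cite{F1} found an analogue in Gromov--Witten theory: if $V$ is globally generated, the genus-$0$ invariants of $X$ are coefficients of the $\sO(-1)$-twisted invariants of $\Pp(V)$. He applied this to compare two fibrations in projective spaces with the same Brauer class. He then asked whether there is a version in higher genus, whether the Brauer class matters, what happens for other fibers, and how the theories of a projective bundle and of its base are related in general.

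A good deal is now known about passing from the base to the total space. In genus $0$ there are the mirror and decomposition theorems of Iritani--Koto \cite{IK} for projective bundles, and the mirror theorem of Ciocan-Fontanine--Koto \cite{CK} for partial flag bundles. In all genera there are formulas for split toric bundles \cite{CGT} and for products with a semisimple factor \cite{Ts}. For non-split $V$, the invariants of $\Pp(V)$ depend only on $X$ and $c(V)$ \cite{F2}, and the preprint \cite{OA} transfers the Virasoro constraints from $X$ to $\Pp(V)$. In the other direction, Manolache \cite{M2}, following work of Gathmann and of Kim, showed that push-forwards of the right dimension are multiples of the virtual class of the base when its moduli space is connected.

We treat both directions in all genera and on the level of virtual classes. We construct a cohomological field theory on the stack of curves with a principal bundle, which governs all bases at once. Its degree-$0$ part gives the splitting principle. For semisimple fibers we determine the whole theory by adapting Teleman's proof \cite{Te} of Givental's formula \cite{Gi}, with a theorem of Cohen--Madsen \cite{CM} in place of the Mumford conjecture. The idea of replacing the target by a stack of bundles is borrowed from the theory of double ramification cycles \cite{BHPSS}.

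\subsection{Statements of results}

Varieties are smooth, projective and connected over $\C$. Homology and cohomology have rational coefficients unless indicated, and the \emph{degree} of a class in $H^{k}$ is $k/2$. We take $n\ge1$ and $\beta\in H_2(X;\Z)$, with $\beta\neq0$ or $2g-2+n>0$. Given $\pi:Y\to X$, let $p$ be the map to $\bM_{g,n}(X,\beta)$ which composes a stable map with $\pi$, forgets all markings after the $n$-th, and stabilizes.

\begin{theo}\label{thm:proj}
Let $\pi:Y\to X$ be a smooth morphism with fibers $\Pp^{r-1}$, $r\geq 2$, and put $h=c_1(T_\pi)/r$. Let $\tilde\beta\in H_2(Y;\Z)$ be a lift of $\beta$. If $0\le k_j\le r-1$ and $\sum_jk_j=(\tilde\beta,c_1(T_\pi))+(r-1)(1-g)$, then
\[
p_*\Big(\prod_{j=1}^nev_j^*h^{k_j}\cap[\bM_{g,n}(Y,\tilde\beta)]^{vir}\Big)=r^g\,[\bM_{g,n}(X,\beta)]^{vir}.
\]
\end{theo}

There is no twisting and no positivity assumption, and $Y$ need not come from a vector bundle. The factor $r^g$ is the familiar virtual count of maps from a fixed curve to $\Pp^{r-1}$ \cite{BDW}. The lifts of $\beta$ form a coset of the subgroup generated by a line in a fiber, so we obtain the following.

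\begin{cor}\label{cor:proj}
Given $g$ and $\beta$, there is exactly one lift $\tilde\beta$ for which $k=(\tilde\beta,c_1(T_\pi))+(r-1)(1-g)$ lies in $[0,r-1]$, and
\[
\langle\sigma_1,\dots,\sigma_n\rangle^X_{g,n,\beta}=r^{-g}\,\langle h^k\pi^*\sigma_1,\pi^*\sigma_2,\dots,\pi^*\sigma_n\rangle^Y_{g,n,\tilde\beta}.
\]
The same holds with powers of $\psi_j$ on the left and of $p^*\psi_j$ on the right.
\end{cor}

Now let a connected linear algebraic group $G$ act on a variety $F$ of dimension $D$. Let $E\to X$ be a principal $G$-bundle and $Y=E\times^GF$. Put $A=H^*(BG)$ and $H=H^*_G(F)$. Then $H$ is a free $A$-module with a perfect Poincar\'e pairing $\eta$, and $H^*(Y)=H^*(X)\otimes_AH$. The class $\beta$ has an image $d(\beta)\in H_2(BG;\Z)=\pi_1(G)$. For $\delta\in H_2^G(F;\Z)/\text{torsion}$, let $\bM_{g,n}(Y,\beta,\delta)$ parametrize the stable maps whose class has images $\beta$ and $\delta$. These images determine the class up to torsion.

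Fix a homogeneous $A$-basis $b_\mu$ of $H$ and put $t=\sum t_\mu b_\mu$, with the usual sign rules for odd classes. Let $\Lambda=\Lambda_0[[t_\mu]]$, where $\Lambda_0$ consists of the series $\sum c_\delta q^\delta$ with finitely many terms below any bound on the degree of a fixed linearized ample bundle. Let $\star$ be the big quantum product at $t$, and let $QH(F)=H^*(F)\otimes\Lambda$ be the nonequivariant quantum cohomology. The \emph{quantum Euler class} $\chi\in QH(F)$ is the image of the diagonal class under $\star$ \cite{Ab}.

\begin{theo}\label{thm:crit}
For each $g\geq0$ the following are equivalent.
\begin{enumerate}
\item $\chi^{g}\ne0$ in $QH(F)$.
\item For all $X,E,\beta,n$ there are $m$, $\delta$ and $a,a_1,\dots,a_m\in H$ with
\[
p_*\Big(ev_1^*a\prod_{j=1}^mev_{n+j}^*a_j\cap[\bM_{g,n+m}(Y,\beta,\delta)]^{vir}\Big)=[\bM_{g,n}(X,\beta)]^{vir}.
\]
\end{enumerate}
In that case $m,\delta,a,a_j$ can be chosen to depend only on $G,F,g$ and $d(\beta)$.
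\end{theo}

So the splitting principle holds in genus $0$ for every fiber. It holds in all genera for every rational homogeneous fiber, because small quantum products of Schubert classes are nonzero and have nonnegative coefficients \cite{FW}. It fails in genus $g\ge2$ for a K3 fiber.

We turn to the opposite direction. Call $F$ \emph{semisimple} if it has no odd cohomology and $QH(F)$ becomes semisimple over the algebraic closure $K$ of the fraction field of $\Lambda$. There is then an orthonormal basis $e_1,\dots,e_r$ with $e_i\star e_j=\delta_{ij}\theta_ie_i$ and $\theta_i\in K^\times$. Let $y_i(d)$ be the eigenvalue on $e_i$ of the Seidel element of $d\in\pi_1(G)$ (see Lemma \ref{lem:tft}).

Let $\hat A$ and $\hat H$ be the completions of $A\otimes K$ and $H\otimes K$ by degree. The $e_i$ lift uniquely to an orthonormal basis $\hat e_i$ of $\hat H$ which diagonalizes the equivariant quantum product. Put
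\[
\sE=c_1^G(T_F)+\sum_\mu(1-\deg b_\mu)t_\mu b_\mu,\qquad \sE\star\hat e_i=\varepsilon_i\hat e_i,
\]
and let $\varepsilon_{i,k}$ be the degree-$k$ part of $\varepsilon_i\in\hat A$. Let $z$ have degree $1$, and let $\Gr$ be the $K$-linear operator multiplying a homogeneous element by its degree. We will see that there is a unique $f_i(z)\in\hat H[[z]]$ with
\begin{equation}\label{eq:f}
z\big(\Gr-\tfrac D2\big)f_i=(\sE-\varepsilon_i)\star f_i,\qquad f_i(0)=\hat e_i.
\end{equation}
Define
\begin{equation}\label{eq:phi}
\varphi_i(z)=\sum_{k\ge2}\frac{\varepsilon_{i,k}}{1-k}-z\log\big(\theta_i\,\eta(f_i(z),1)\big)\in\hat A[[z]].
\end{equation}
For a family $\varpi$ of pointed curves with a $G$-bundle $P$, and $c\in A$, put $\kappa(z^kc)=\varpi_*\big(c_1(\omega_{\log})^k\,c(P)\big)$, and extend linearly.

\begin{theo}\label{thm:formula}
If $F$ is semisimple, then for all $g$ and $a_1,\dots,a_n\in H$,
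\begin{multline}\label{eq:main}
\sum_{m,\delta}\frac{q^\delta}{m!}\,p_*\Big(\prod_{j=1}^nev_j^*a_j\prod_{j=1}^mev_{n+j}^*t\cap[\bM_{g,n+m}(Y,\beta,\delta)]^{vir}\Big)\\
=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\big(C_\Gamma\cap[\bM_\Gamma(X)]^{vir}\big).
\end{multline}
Here $\Gamma$ runs over the dual graphs of $\bM_{g,n}(X,\beta)$, with a genus and a curve class at each vertex, $\xi_\Gamma:\bM_\Gamma(X)\to\bM_{g,n}(X,\beta)$ is the gluing map, and $C_\Gamma$ is the sum, over all colorings of the vertices by $1,\dots,r$, of the product of the following factors:
\begin{itemize}
\item $\theta_i^{2g(v)-2+n(v)}\,y_i(d(v))\exp\kappa(\varphi_i)$ for a vertex $v$ of color $i$, genus $g(v)$ and valence $n(v)$, on which the bundle has degree $d(v)\in\pi_1(G)$;
\item $\eta(f_i(\psi_j),a_j)$ for the $j$-th leg, if its vertex has color $i$;
\item $\dfrac{\delta_{ii'}-\eta(f_i(\psi),f_{i'}(\psi'))}{\psi+\psi'}$ for an edge whose ends have colors $i,i'$.
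\end{itemize}
At a leg or an edge, $A$ acts by the characteristic classes of $E$ evaluated at that point.
\end{theo}

The right side is a finite sum. Its integrals are descendant invariants of $X$, with coefficients taken from the genus-$0$ theory of the $G$-variety $F$. Descendants of $Y$ follow by the splitting axiom, since $\psi_j-p^*\psi_j$ is the boundary divisor where the $j$-th marking lies on a rational tail inside a fiber. The theorem covers non-split projective bundles, Brauer--Severi schemes, flag bundles of vector bundles, and many fibers with no suitable torus action.

Without semisimplicity we can still say what the theory of $Y$ depends on.

\begin{theo}\label{thm:char}
Let $F$ be arbitrary. Suppose that two $G$-bundles $E_1,E_2$ induce the same map $A\to H^*(X)$, and that $d_1(\beta)=d_2(\beta)$ for all effective $\beta$. Identify $H^*(Y_1)$ and $H^*(Y_2)$ with $H^*(X)\otimes_AH$. Then $Y_1$ and $Y_2$ have the same descendant invariants in every genus and every class $(\beta,\delta)$.
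\end{theo}

For a $\Pp^{r-1}$-fibration, $d(\beta)\in\Z/r$ is the residue of $(\tilde\beta,c_1(T_\pi))$ for any lift $\tilde\beta$. It is this residue, and not the Brauer class, that the invariants detect.

\begin{theo}\label{thm:brauer}
Let $Y_1,Y_2$ be $\Pp^{r-1}$-fibrations over $X$, with arbitrary Brauer classes. Let $\scrF:H^*(Y_1)\to H^*(Y_2)$ be an isomorphism of $H^*(X)$-algebras preserving $c_1(T_\pi)$.
\begin{enumerate}
\item If $d_1=d_2$ on effective classes, then $\scrF$ preserves the descendant invariants of all genera and all classes $(\beta,\delta)$.
\item Conversely, if $\scrF$ preserves these invariants, then $d_1(\beta)=d_2(\beta)$ whenever $X$ has a nonzero primary invariant of class $\beta$.
\item If $\scrF$ sends integral classes to integral classes and $H^3(X;\Z)$ is torsion-free, then $d_1=d_2$.
\end{enumerate}
\end{theo}

The application in \cite[\S0.1]{F1} asserts that an integral $\scrF$ preserves the genus-$0$ invariants whenever the Brauer classes agree. When $H^3(X;\Z)$ is torsion-free, Theorem \ref{thm:brauer} extends this to all genera and removes the Brauer hypothesis. When there is torsion, the assertion needs an extra hypothesis such as the one in (1): Example \ref{ex:enriques} is a counterexample to it as stated.

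\subsection{Some further questions}

We use the connectedness of $G$ throughout. In particular, the Cohen--Madsen theorem needs $BG$ to be simply connected.

\begin{ques}
If $G$ is disconnected, does \eqref{eq:main} hold with the $r$ copies of $X$ replaced by the \'etale cover of $X$ that parametrizes the idempotents?
\end{ques}

The proof of Theorem \ref{thm:formula} is topological, which leaves the following open.

\begin{ques}
Does \eqref{eq:main} hold in Chow groups for algebraic insertions?
\end{ques}

\subsection{Structure of the paper}

Section \ref{sec:univ} constructs the universal classes. Their degree-$0$ part is computed in section \ref{sec:split}, which proves Theorems \ref{thm:proj} and \ref{thm:crit}. Section \ref{sec:ss} proves Theorem \ref{thm:formula}, with the identification of $f_i$ and $\varphi_i$ deferred to Appendix \ref{app:comp}. Section \ref{sec:app} proves Theorems \ref{thm:char} and \ref{thm:brauer}, using a general fact from Appendix \ref{app:pure}.

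\section{Universal classes on the stack of bundles}\label{sec:univ}

We use virtual pull-backs and Gysin maps for Artin stacks, with their functoriality and base change properties \cite{M1,Kh}.

\subsection{The construction}

Let $\fM_{g,n}$ be Costello's stack of weighted prestable curves \cite{Co}. Each irreducible component has a weight in $\Z_{\ge0}$, weights add when nodes are smoothed, and components of weight $0$ are stable. This stack is \'etale over the stack of prestable curves. For fixed total weight it is of finite type, and forgetting a marking gives the universal curve. Let $\fB_{g,n}$ be the stack of weighted curves $C$ with a principal $G$-bundle $P$. It is smooth over $\fM_{g,n}$, and each marking defines a map $\fB_{g,n}\to BG$. Taking degrees for a polarization of $X$ as weights and pulling back $E$, we obtain
\[
s:\bM_{g,n}(X,\beta)\to\fB_{g,n}.
\]

A \emph{contraction} is a map $c:\tilde C\to C$ of prestable curves with $Rc_*\sO=\sO$; it collapses some rational trees. As in \cite{Be}, the stack of contractions is \'etale over the stack of source curves and flat over the stack of target curves. Let $\fD_m\to\fB_{g,n}$ parametrize contractions to $C$ from $(n+m)$-pointed curves, matching the first $n$ markings. It is a smooth stack, flat over $\fB_{g,n}$.

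Let $\fS_{m,\delta}\to\fD_m$ parametrize the stable maps $u:\tilde C\to P\times^GF$ of class $\delta$ that lift $c$. It has the relative perfect obstruction theory given by $H^\bullet(\tilde C,u^*T_F)$, where $T_F$ stands for the vertical tangent bundle. The composite $p:\fS_{m,\delta}\to\fB_{g,n}$ is proper and of Deligne--Mumford type. Indeed, it is the fiber over $\mathrm{id}_C$ of the stabilization morphism from stable maps to $P\times^GF$ to $n$-pointed stable maps to $C$. Flat pull-back followed by virtual pull-back defines $p^!$, and hence a Gysin map $p_*$ on cohomology. It lowers degrees by $(\delta,c_1^G(T_F))+D(1-g)+m$. Put
\[
\Omega_{g,n}(a_1,\dots,a_n)=\sum_{m,\delta}\frac{q^\delta}{m!}\,p_*\Big(\prod_{j=1}^nev_j^*a_j\prod_{j=1}^mev_{n+j}^*t\Big).
\]
Stable maps of bounded degree form a bounded family. So on each quasi-compact open substack of $\fB_{g,n}$, each graded piece of $\Omega_{g,n}$ has coefficients in $\Lambda$. The class is $A$-linear in each argument, through the corresponding marking. It is pulled back from the stack without weights.

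\begin{prop}\label{prop:pull}
For any $F$, the left side of \eqref{eq:main} equals
\[
s^*\Omega_{g,n}(a_1,\dots,a_n)\cap[\bM_{g,n}(X,\beta)]^{vir}.
\]
The same holds when $\psi$-classes of $\tilde C$ are inserted in both expressions.
\end{prop}

\begin{proof}
Write $M=\bM_{g,n}(X,\beta)$. A stable map $\tilde C\to Y$ is the same as a stable map $f:C\to X$, a contraction $c:\tilde C\to C$, and a stable lift of $c$ to $f^*Y$. Thus
\[
\bM_{g,n+m}(Y,\beta,\delta)=M\times_{\fB_{g,n}}\fS_{m,\delta}.
\]
The intermediate stack $M\times_{\fB_{g,n}}\fD_m$ parametrizes prestable maps $\tilde C\to X$. Since $Rc_*\sO=\sO$, its obstruction theory $H^\bullet(\tilde C,c^*f^*T_X)$ is pulled back from $M$. Its virtual class is therefore the flat pull-back of $[M]^{vir}$. The sequence $0\to T_\pi\to T_Y\to\pi^*T_X\to0$ gives a compatible triple of obstruction theories over the stack of curves $\tilde C$. By functoriality, $[\bM_{g,n+m}(Y,\beta,\delta)]^{vir}=p^![M]^{vir}$. Base change for $p_*$ finishes the proof.
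\end{proof}

\subsection{Basic properties}

For a weighted dual graph $\Gamma$, let $\xi_\Gamma:\fB_\Gamma\to\fB_{g,n}$ be the base change of the gluing map $\prod_v\fM_{g(v),n(v)}\to\fM_{g,n}$. The stack $\fB_\Gamma$ maps to $\fB_{g(v),n(v)}$ for every vertex and to $BG$ for every edge. Let $\varpi:\fC\to\fB_{g,n}$ be the universal curve. It maps to $\fB_{g,n+1}$, and we pull back $\Omega_{g,n+1}$ to it.

\begin{prop}\label{prop:axioms}
Let $a=(a_1,\dots,a_n)$ be homogeneous classes.
\begin{enumerate}
\item (Gluing) $\xi_\Gamma^*\Omega_{g,n}$ is the product of the $\Omega_{g(v),n(v)}$, contracted with $\eta^{-1}$ along the edges.
\item (Unit) $\Omega_{g,n+1}(a,1)=\varpi^*\Omega_{g,n}(a)$ on $\fC$.
\item (Homogeneity)
$\Gr\Omega_{g,n}(a)+\varpi_*\Omega_{g,n+1}(a,\sE)=\big(\sum\deg a_j+D(g-1)\big)\Omega_{g,n}(a)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) It suffices to treat one edge. Over a node of $C$, the two branches are joined in $\tilde C$ by a chain of nodes, and the smoothing parameter of the node of $C$ is the product of their smoothing parameters. So the pull-back of $\xi_\Gamma$ to $\fD_m$ is, as a cycle, the sum over the choices of one node in the chain. Cutting $\tilde C$ at this node gives a contraction for each vertex of $\Gamma$ and a distribution of the $m$ extra markings. A lift $u$ is a lift on the cut curve with equal values at the two new markings. By the normalization sequence, the virtual classes are related by the Gysin pull-back along the diagonal of $[F/G]\to BG$. The class of this diagonal is $\eta^{-1}$.

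(2) Over $\fC$, the stack defining $\Omega_{g,n+1}$ is $\fS_{m+1,\delta}$. This is the universal curve over $\fS_{m,\delta}$, with the pulled-back virtual class. Its map to $\fS_{m,\delta}\times_{\fB_{g,n}}\fC$ is a base change of the universal contraction over $\fD_m$, which is birational.

(3) By the same description, $\varpi_*\Omega_{g,n+1}(a,\sE)$ is obtained from $\Omega_{g,n}(a)$ by multiplying the term $q^\delta t_{\mu_1}\cdots t_{\mu_m}$ by $(\delta,c_1^G(T_F))+\sum_j(1-\deg b_{\mu_j})$. Now count degrees.
\end{proof}

We also need the topology of the locus of smooth curves, which follows from Atiyah--Bott \cite{AB}; see \cite{ERW} for the version with varying curve when $G=\C^*$. Fix a smooth $G$-bundle of degree $d\in\pi_1(G)$ on a pointed surface $\Sigma$. Pairs consisting of a complex structure on $\Sigma$ and a $\bar\partial$-operator on the bundle form a contractible space. Moreover $BG$ is rationally a product of Eilenberg--MacLane spaces. These two facts give the following.

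\medskip\noindent
(AB) \emph{The connected components $\fB^\circ_{g,n}$ of the locus of smooth curves are indexed by the weight and by $d\in\pi_1(G)$. Up to homotopy, $\fB^\circ_{g,n}$ is the bundle over $B\mathrm{Diff}^+(\Sigma,x_1,\dots,x_n)$ with fiber $\Map_d(\Sigma,BG)$. The cohomology ring of this fiber is generated by the K\"unneth components of the characteristic classes of the universal bundle.}

\section{The splitting principle}\label{sec:split}

Smooth curves are dense in the smooth stack $\fB_{g,n}$. By (AB), the degree-$0$ part of $\Omega_{g,n}(a)$ therefore depends only on the total degree $d$ of the bundle. Call it $\omega^d_{g,n}(a)\in\Lambda$. It depends only on the images of the $a_j$ in $H^*(F)$. The next lemma is an algebraic form of Seidel's representation \cite{Se}.

\begin{lem}\label{lem:tft}
Define $S_d\in QH(F)$ by $\omega^d_{0,1}(a)=\int_Fa\star S_d$. Then $d\mapsto S_d$ is a homomorphism $\pi_1(G)\to QH(F)^\times$, and
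\[
\omega^d_{g,n}(a_1,\dots,a_n)=\int_Fa_1\star\dots\star a_n\star\chi^g\star S_d.
\]
\end{lem}

\begin{proof}
On stable curves with the trivial bundle, $\Omega$ is the Gromov--Witten theory of $F$. Hence $\omega^0_{g,n}(a)=\int_Fa_1\star\dots\star a_n\star\chi^g$ when $2g-2+n>0$. Gluing a rational tail with a bundle of degree $d'$ gives
\begin{equation}\label{eq:tail}
\omega^{d+d'}_{g,n}(a)=\omega^d_{g,n+1}(a,S_{d'}).
\end{equation}
The case $d=d'=0$, $(g,n)=(0,3)$ shows that $S_0=1$. Using \eqref{eq:tail} twice, we get $\omega^d_{g,n}(a)=\omega^0_{g,n+2}(a,S_d,1)$, which is the stated formula. The case $(g,n)=(0,1)$ of \eqref{eq:tail} now reads $S_{d+d'}=S_d\star S_{d'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Suppose $\chi^g\ne0$, and let $d=d(\beta)$. Since $S_d$ is invertible, some homogeneous $a$ has $\int_Fa\star\chi^g\star S_d\ne0$. Choose a monomial $q^\delta t_{\mu_1}\cdots t_{\mu_m}$ occurring in this series. On bundles of degree $d$, its coefficient in $\Omega_{g,n}(a,1,\dots,1)$ is a homogeneous class with nonzero degree-$0$ part. So it is a nonzero constant. Rescale $a$ and apply Proposition \ref{prop:pull}. Conversely, (2) with $X$ a point and $n=3$ shows that $\omega^0_{g,3}\neq0$, so $\chi^g\ne0$.
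\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
The fibration is associated with a bundle for $G=PGL_r$. The stabilizer of a point of $F=\Pp^{r-1}$ has Levi factor $GL_{r-1}$. So $c_1^G(T_F)$ identifies $H_2^G(F;\Z)$ with $\Z$, and we identify its quotient $\pi_1(G)$ with $\Z/r$. The class $\tilde\beta$ is determined by $\beta$ and $\delta=(\tilde\beta,c_1(T_\pi))$. Set $t=0$. In $QH(F)$ we have $h^r=q^r$ and $\chi=rh^{r-1}$, and the quantum powers $h^k$ with $0\le k<r$ are the classical ones.

We compute $S_{-1}$ on the bundle of lines in $\sO^{r-1}\oplus\sO(-1)$ over $\Pp^1$. A subbundle $\sO(-k)$, $k\geq0$, gives a section with $\delta=rk-1$. For degree reasons only $\delta=-1$ contributes to $\omega^{-1}_{0,1}$. The stable maps in this class are the sections with $k=0$. Their normal bundle is $\sO^{r-2}\oplus\sO(-1)$, so they are unobstructed, and evaluation identifies their moduli space with a hyperplane in $F$. Thus $S_{-1}=h/q$, and $S_{d(\beta)}=(q/h)^\delta$.

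By Lemma \ref{lem:tft} and the hypothesis on $\sum k_j$,
\[
\omega^{d(\beta)}_{g,n}(h^{k_1},\dots,h^{k_n})=r^gq^\delta\int_Fh^{\sum k_j+g(r-1)-\delta}=r^gq^\delta.
\]
The same hypothesis says that the coefficient of $q^\delta$ in $\Omega_{g,n}(h^{k_1},\dots,h^{k_n})$ has degree $0$. So it equals $r^g$, and Proposition \ref{prop:pull} applies.
\end{proof}

\section{Semisimple fibers}\label{sec:ss}

In this section $F$ is semisimple, and cohomology has coefficients in $K$ and is completed by degree. Lemma \ref{lem:tft} becomes
\begin{equation}\label{eq:tft}
\omega^d_{g,n}(e_{j_1},\dots,e_{j_n})=\sum_i\delta_{ij_1}\cdots\delta_{ij_n}\,\theta_i^{2g-2+n}y_i(d).
\end{equation}
Following \cite{Te}, we first determine $\Omega$ on smooth curves of large genus, and then show that this determines it everywhere.

\subsection{Stable cohomology}

Let $B=A[z]\otimes K$. Let $\sK$ be the polynomial algebra on symbols $\kappa(\varphi)$ of degree $\deg\varphi-1$, where $\varphi$ runs over a homogeneous basis of $B_{\ge2}$. We give $\sK$ the coproduct $\Delta$ for which these generators are primitive. Fix $k\geq 0$ and put $g_0=4k+6$.

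\begin{lem}\label{lem:stable}
For $g\ge g_0$ and any stack $T$ over $(BG)^n$, the natural map
\[
\sK\otimes H^*(T)[\psi_1,\dots,\psi_n]\to H^*\big(\fB^\circ_{g,n}\times_{(BG)^n}T\big)
\]
is an isomorphism in degrees $\le k$.
\end{lem}

\begin{proof}
The cotangent lines give a map from the fiber product to $T\times(B\C^*)^n$. By (AB), its homotopy fiber is a component of the space of surfaces of genus $g$ with $n$ parametrized boundary circles and a map to $BG$ that is prescribed on the boundary. As $BG$ is simply connected, the theorem of Cohen--Madsen \cite[Corollary 0.2, Theorem 0.3]{CM} applies. It says that the cohomology of such a component is freely generated by the classes $\kappa(\varphi)$ in real degrees $\le(g-4)/2$. These classes are defined on the total space, so the Leray--Hirsch argument applies in this range.
\end{proof}

\subsection{Smooth curves}

Take $T=(BG)^n$. For $g\ge g_0$, the restriction of $\Omega_{g,n}(a)$ to smooth curves with a bundle of degree $d$ is an element
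\[
W^d_g(a)\in\sK\otimes B^{\otimes n},
\]
well defined modulo degrees $>k$. The variable $z$ in the $j$-th factor stands for $\psi_j$. To \emph{freeze} a leg means to apply the augmentation $B\to K$ to its factor. The input of a frozen leg matters only through its image in $H^*(F)\otimes K$, and we underline it.

\begin{lem}\label{lem:sew}
Let $g_1,g_2\ge g_0$, and let $a,a'$ be lists of inputs, not both empty. Modulo degrees $>k$,
\[
\Delta W^{d_1+d_2}_{g_1+g_2}(a,a')=\sum_{\mu,\nu}\eta^{\mu\nu}\,W^{d_1}_{g_1}(a,b_\mu)\otimes W^{d_2}_{g_2}(b_\nu,a').
\]
Here the two copies of $A$ at the contracted legs are identified, and their $\psi$-variables are set to $z$ and $-z$.
\end{lem}

\begin{proof}
Let $\fZ$ be the locus of curves with exactly one node, of the indicated type. It is a smooth divisor in the open substack $\fB^\circ_{g_1+g_2,n}\cup\fZ$. The polynomial $W$ defines a class on this substack. In degrees $\le k$ the difference $\Omega-W$ vanishes off $\fZ$, so it is a push-forward from $\fZ$. Its restriction to $\fZ$ is then divisible by $\psi+\psi'$. Applying Lemma \ref{lem:stable} twice, we have $H^*(\fZ)=\sK\otimes\sK\otimes B^{\otimes n}\otimes A[\psi,\psi']$ in this range. Each $\kappa(\varphi)$ restricts to $\Delta\kappa(\varphi)$. Now use gluing and set $\psi'=-\psi$.
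\end{proof}

\begin{prop}\label{prop:smooth}
There are $\varphi_i\in\hat A[[z]]$ with terms of degree $\ge2$, and $f_i(z)\in\hat H[[z]]$ congruent to $e_i$ modulo $z$ and $A_{>0}$, such that $\eta(f_i(z),f_j(-z))=\delta_{ij}$ and the following holds. For every $k$ and every $g\ge2g_0$, modulo degrees $>k$,
\[
W_g^d(a_1,\dots,a_n)=\sum_i\theta_i^{2g-2+n}y_i(d)\,e^{\kappa(\varphi_i)}\prod_j\eta(f_i(\psi_j),a_j).
\]
\end{prop}

\begin{proof}
For a list $a$ of length $n\ge0$, put $Q_i(a)=\theta_i^{1-2g_0-n}\,W^0_{g_0}(a,\ue_i)$. In Lemma \ref{lem:sew} take $(g_1,d_1)=(g_0,0)$. Freeze the node and all legs on the second side, and apply the counit to the second copy of $\sK$. By \eqref{eq:tft}, for $g\ge2g_0$ and $n+l\ge1$ we obtain
\begin{equation}\label{eq:Q}
W^d_g(a,\ue_{j_1},\dots,\ue_{j_l})=\sum_i\delta_{ij_1}\cdots\delta_{ij_l}\,\theta_i^{2g-2+n+l}y_i(d)\,Q_i(a).
\end{equation}
The case $l=1$ shows that the $Q_i(a)$ for different $k$ are compatible, so they define formal series.

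Next take $g_1,g_2\ge2g_0$ and the lists $(a,\ue_i)$ and $a'$. Freezing the node and using \eqref{eq:Q}, we get
\begin{equation}\label{eq:group}
\Delta Q_i(a,a')=Q_i(a)\otimes Q_i(a').
\end{equation}
Thus $Q_i(\emptyset)$ is group-like, with constant term $1$ by \eqref{eq:tft}. Its logarithm is primitive, hence equal to $\kappa(\varphi_i)$ for some $\varphi_i$.

For a single input $b$, the counit applied to $Q_i(b)$ is $A$-linear in $b$. So it has the form $\eta(f_i(z),b)$, and $f_i\equiv e_i$ by \eqref{eq:tft}. Applying the counit to the second factor of \eqref{eq:group} gives $Q_i(a,b)=Q_i(a)\,\eta(f_i,b)$. By induction,
\[
Q_i(a)=e^{\kappa(\varphi_i)}\prod_j\eta(f_i(\psi_j),a_j).
\]
The formula for $W$ is now the case $l=0$ of \eqref{eq:Q}. Finally, apply Lemma \ref{lem:sew} to $a=\ue_i$ and $a'=\ue_j$ without freezing the node. Taking both counits gives $\delta_{ij}=\eta(f_i(z),f_j(-z))$.
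\end{proof}

\subsection{Nodal curves}

Form $C_\Gamma$ as in Theorem \ref{thm:formula}, using the series of Proposition \ref{prop:smooth}. The edge factors are power series by the orthogonality relation. Define
\[
\Omega'_{g,n}=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}C_\Gamma
\]
on $\fB_{g,n}$, where $\Gamma$ runs over weighted graphs and $d(v)$ is a locally constant function on $\fB_\Gamma$. The sum is finite for each total weight.

The classes $\Omega'$ satisfy the gluing property, by the usual argument for $R$-matrix actions \cite{PPZ}. Indeed, pull back along a graph with one edge, using the rule for intersecting boundary strata \cite{BS}. Each resulting graph has a distinguished edge, which arises in two ways. It may come from degenerating a vertex of $\Gamma$. This contributes $\delta_{ii'}$, because $2g-2+n$, $d$ and $\kappa$ are additive. Or it may be an edge of $\Gamma$. Then the excess class $-(\psi+\psi')$ appears, and the contribution is $\eta(f_i(\psi),f_{i'}(\psi'))-\delta_{ii'}$. The sum of the two contributions is the contraction of two leg factors, as required.

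\begin{prop}\label{prop:unique}
$\Omega_{g,n}=\Omega'_{g,n}$ for all $g\ge0$ and $n\ge1$.
\end{prop}

\begin{proof}
Let $\Xi=\Omega-\Omega'$, and let $\fB^{\le m}_{g,n}$ be the open substack of curves with at most $m$ nodes. For fixed total weight the number of nodes is bounded. So it suffices to show, by induction on $m$, that $\Xi$ vanishes on $\fB^{\le m}_{g,n}$ for all $g$ and $n$. The case $m=-1$ is empty. Fix $k$, work in degrees $\le k$, and put $\gamma=2g_0$. By Proposition \ref{prop:smooth}, $\Xi$ vanishes on smooth curves of genus $\ge\gamma$. Call the component $v$ that contains the last marking \emph{special}.

\smallskip
\emph{Step 1: $\Xi$ vanishes on the open substack $\fU\subset\fB^{\le m}_{g+\gamma,n}$ where the special component has geometric genus $\ge\gamma$.}

Fix the total weight. Consider the triple
\[
\tau=\big(\text{weight of }v,\ 2g(v)-2+n(v),\ g(v)\big),
\]
ordered lexicographically. It takes finitely many values. Smoothing a node away from $v$ does not change $\tau$. Smoothing a node on $v$ increases $\tau$ strictly: either $v$ absorbs a component of positive weight, or it absorbs a component of weight $0$, which is stable, or it loses a loop and gains genus. Hence $\fU_{\ge\tau}$ is open, and the level set $\fU_\tau$ is smooth and closed in it.

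The stack $\fU_\tau$ has a finite \'etale cover by open substacks of stacks $\fB_\Gamma$. Here every edge of $\Gamma$ meets $v$, the curve at $v$ is smooth, and the curves at the other vertices have at most $m-1$ nodes. By gluing and the inductive hypothesis, $\Xi$ vanishes on this cover, and so on $\fU_\tau$.

The cover is a disjoint union of stacks $\fB^\circ_{g(v),n(v)}\times_{(BG)^{n(v)}}T$. On it, the Euler class of the normal bundle of $\fU_\tau$ is the product of $-(\psi+\psi')$ over the edges. Up to sign, each factor is monic in one of the free variables $\psi$ of Lemma \ref{lem:stable}. So multiplication by the Euler class is injective as long as the product has degree $\le k$. By the Gysin sequence, a class of degree $\le k$ on $\fU_{\ge\tau}$ that vanishes on both $\fU_{>\tau}$ and $\fU_\tau$ is zero. Descending induction on $\tau$ completes Step 1.

\smallskip
\emph{Step 2: $\Xi$ vanishes on $\fB^{\le m}_{g,n}$.}

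Attach at the last marking a smooth two-pointed curve of genus $\gamma$, weight $0$ and degree $0$, whose free marking becomes the new last marking. This gives a locus
\[
\fZ=\fB^{\le m}_{g,n}\times_{BG}\fB^\circ_{\gamma,2}\subset\fB_{g+\gamma,n}.
\]
The generizations of points of $\fZ$ form an open substack. In it, $\fZ$ is the lowest level set of $\tau$, and is a smooth closed divisor. Off $\fZ$ the new node has been smoothed, so the complement of $\fZ$ lies in $\fU$. By Step 1, $\Xi_{g+\gamma,n}|_\fZ$ is divisible by $\psi_n+\psi'$, the sum of the $\psi$-classes at the new node. On the other hand, gluing gives
\[
\Xi_{g+\gamma,n}(a_1,\dots,a_{n-1},b)|_\fZ=\sum_{\mu,\nu}\eta^{\mu\nu}\,\Xi_{g,n}(a_1,\dots,a_{n-1},b_\mu)\,W^0_\gamma(b_\nu,b).
\]
By Lemma \ref{lem:stable} with $T=\fB^{\le m}_{g,n}\times BG$, we may set $\psi'=-\psi_n$, apply the counit of $\sK$, and freeze $b$ at $e_i$. The result is
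\[
\theta_i^{2\gamma}\,\Xi_{g,n}\big(a_1,\dots,a_{n-1},f_i(-\psi_n)\big)=0\quad\text{on }\fB^{\le m}_{g,n}.
\]
The $f_i(-z)$ form a basis of $\hat H[[z]]$ over $\hat A[[z]]$. So $\Xi_{g,n}=0$ on $\fB^{\le m}_{g,n}$ in degrees $\le k$, and $k$ was arbitrary.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:formula}}

Combine Propositions \ref{prop:pull} and \ref{prop:unique}. By the splitting axiom for $X$, the class $s^*\Omega'_{g,n}\cap[\bM_{g,n}(X,\beta)]^{vir}$ is the right side of \eqref{eq:main}. Appendix \ref{app:comp} shows that the series of Proposition \ref{prop:smooth} are the ones given by \eqref{eq:f} and \eqref{eq:phi}. \qed

\begin{ex}
If $c_1(T_F)\star$ has distinct eigenvalues at $t=0$, the whole proof can be run at $t=0$. For $F=\Pp^{r-1}$ and $G=PGL_r$ we have $A=\Q[c_2,\dots,c_r]$. Let $\zeta$ be a primitive $r$-th root of unity, and let $h_i\in\hat A$ be the root of $h^r+c_2h^{r-2}+\dots+c_r=q^r$ with constant term $\zeta^iq$. Then
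\[
\varepsilon_i=rh_i,\qquad\theta_i^2=r(\zeta^iq)^{r-1},\qquad y_i(d)=\zeta^{-id}.
\]
As a check, take $r=2$ and $d=0$. On smooth curves, the formula says that the degree-$1$ part of $\Omega_{0,3}(1,1,1)$ is $q^{-2}\kappa(c_2)$. Indeed $\kappa(c_2)$ is the class of the jumping divisor, over which the ruled surface has a $(-2)$-section.
\end{ex}

\section{Characteristic classes and $\Pp^{r-1}$-fibrations}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:char}]
The divisor and dilaton equations reduce us to our standing assumptions on $(g,n,\beta)$. Let $s_1,s_2:M=\bM_{g,n}(X,\beta)\to\fB_{g,n}$ be the two classifying maps. They induce the same map to $\fM_{g,n}$, and their images lie in a common quasi-compact open substack. Insertions from $H^*(X)$ are pulled back from $M$. So by Proposition \ref{prop:pull} it suffices to show that $s_1^*\Theta$ and $s_2^*\Theta$ act equally on $[M]^{vir}$, where $\Theta=p_*\big(\prod_j\psi_j^{k_j}ev_j^*a_j\big)$ and $a_j\in H$.

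The Hodge structure on $H$ is pure, and pull-backs and Gysin maps are morphisms of mixed Hodge structures. Hence $\Theta$ is pure in the sense of Appendix \ref{app:pure}. By Proposition \ref{prop:pure} we may assume that $\Theta$ has the form \eqref{eq:standard}. By base change, $s_i^*\Theta\cap[M]^{vir}$ is then pushed forward from $\fN\times_{\fM_{g,n}}M$. It is the image of the refined pull-back of $[M]^{vir}$, capped with $\alpha$, with characteristic classes of $E_i$, and with a locally constant function of the degrees of $E_i$ on subcurves. None of these depends on $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:brauer}]
We have $H^*(Y_i)=H^*(X)[h]/(h^r+c_2h^{r-2}+\dots+c_r)$, where the $c_j$ are the characteristic classes of the $PGL_r$-bundle $E_i$. Since $\scrF$ fixes $h$ and $H^*(X)$, these classes agree for $i=1,2$, and $\scrF$ is the identification used in Theorem \ref{thm:char}. This proves (1).

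In (2), Corollary \ref{cor:proj} gives a nonzero invariant of $Y_1$ in some class $(\beta,\delta)$. So $Y_2$ also has a curve in this class, and $d_1(\beta)\equiv\delta\equiv d_2(\beta)$ modulo $r$.

In (3), the group $H_2(X;\Z)$ is torsion-free. The transpose of $\scrF$ preserves integrality of classes in $H_2$. It therefore sends a lift of $\beta$ to $Y_2$ to a lift of $\beta$ to $Y_1$ with the same degree against $c_1(T_\pi)$.
\end{proof}

The next two examples show that equality of the Brauer classes is neither necessary nor sufficient.

\begin{ex}
Let $X=C\times C'$, where the curves have positive genus and there is no nonzero homomorphism between their Jacobians. Take $x\in H^1(C;\Z/r)$ and $x'\in H^1(C';\Z/r)$ of order $r$. Through the Heisenberg subgroup $(\Z/r)^2\subset PGL_r$ they define a flat $\Pp^{r-1}$-fibration $Y$, with obstruction class $\pm x\cup x'\in H^2(X;\Z/r)$. This is not the reduction of a divisor class, so $Y$ has nonzero Brauer class. But it vanishes on all algebraic curves, and the rational characteristic classes of $Y$ vanish. So $Y$ has the same invariants as $X\times\Pp^{r-1}$.
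\end{ex}

\begin{ex}\label{ex:enriques}
Let $S$ be an Enriques surface. Its Brauer group is $\Z/2$. The nonzero class has index $2$ by \cite{dJ}. On a smooth surface it is then represented by an Azumaya algebra of degree $2$, that is, by a $\Pp^1$-fibration $Y_S\to S$. Let $X$ be the blow-up of $S$ at two points, with exceptional curves $C_1,C_2$. The pull-back of $Y_S$ restricts to $C_i\times\Pp^1$ over $C_i$. Let $Y_i\to X$ be its elementary transformation along $C_i\times\{pt\}$. The fibrations $Y_1$ and $Y_2$ have the same generic fiber, hence the same nonzero Brauer class.

The two fibrations lie in one connected family, obtained by moving the chosen points. So they have the same number $\int h^3$, and hence the same $c_2\in H^4(X)=\Q$. This gives an isomorphism $\scrF$ as in Theorem \ref{thm:brauer}.

We claim that $\scrF$ identifies the integral lattices. Since $H^2(Y_i,\sO)=0$, the group $H^2(Y_i;\Z)$ is generated by divisor classes. No divisor has odd degree on the fibers, because the Brauer class is nonzero. So this group is generated by $H^2(X;\Z)$ and $c_1(T_\pi)$, which proves the claim for $H^2$. Poincar\'e duality gives it for $H^4$. It is clear for $H^0$ and $H^6$, and there is no odd rational cohomology. Thus all hypotheses of the theorem on $\Pp^n$-fibrations in \cite{F1} hold.

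Consider the numerical curve class with image $[C_1]$ and $\delta=-1$. As $C_1^2<0$, the only effective curve on $X$ numerically equivalent to $C_1$ is $C_1$ itself. Over $C_1$, the fibration $Y_1$ is the Hirzebruch surface $\mathbb F_1$. For $\sigma\in H^2(X)$, Theorem \ref{thm:proj} gives $\langle\pi^*\sigma\rangle^{Y_1}_{0,1}=(C_1,\sigma)$ in this class. Over $C_1$, the fibration $Y_2$ is $\Pp^1\times\Pp^1$. There $\delta$ is always even, so the moduli space for $Y_2$ is empty. Hence the genus-$0$ invariants differ.

The argument in \cite{F1} does not apply here because the integrality of $\scrF$ is lost after base change along $Y_1\to X$.
\end{ex}

\appendix

\section{Pure classes on the stack of bundles}\label{app:pure}

We use mixed Hodge theory for stacks of finite type with affine stabilizers \cite{Tu}. Our stacks have affine stabilizers because $n\ge1$. If such a stack is smooth, its $H^j$ has weights $\ge j$, and we call the classes in $W_jH^j$ \emph{pure}. Strictness of morphisms of mixed Hodge structures gives two standard facts about smooth stacks of this kind.
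\begin{itemize}
\item[(i)] A pure class on an open substack extends to a pure class.
\item[(ii)] A pure class that vanishes off a smooth closed substack is the push-forward of a pure class on that substack.
\end{itemize}

For a weighted graph $\Gamma$ and integers $l(v)\ge0$, let $\fN=\prod_v\fM_{g(v),n(v)+l(v)}$, with the weights prescribed by $\Gamma$. Forgetting the extra markings and gluing defines a proper map of smooth stacks $\fN\to\fM_{g,n}$. Let $\nu$ be its base change to $\fB_{g,n}$. Consider the classes
\begin{equation}\label{eq:standard}
\nu_*\Big(1_{\mathbf d}\cdot\alpha\cdot\prod_jev_j^*c_j\Big).
\end{equation}
Here $\alpha\in H^*(\fN)$ is pure, the $c_j\in A$ are evaluated at the extra markings, and $1_{\mathbf d}$ is the indicator function of a distribution $\mathbf d$ of degrees over the vertices. These classes are pure.

\begin{prop}\label{prop:pure}
On any quasi-compact open substack $\fU\subset\fB_{g,n}$, the classes \eqref{eq:standard} span the pure cohomology.
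\end{prop}

\begin{proof}
First suppose $\fU\subset\fB^\circ_{g,n}$. Let $\rho:\fB^\circ_{g,n}\to\fM^\circ$ be the projection to the stack of smooth curves, and let $\varpi^l:\mathcal C^l\to\fM^\circ$ be the $l$-th fiber power of the universal curve. Each tuple $c_1,\dots,c_l\in A$ defines, up to a shift, a morphism
\[
R\varpi^l_*\Q\to R\rho_*\Q,\qquad\alpha\mapsto\varpi^l_*\big(\alpha\cdot c_1(P)\boxtimes\dots\boxtimes c_l(P)\big).
\]
By (AB), these morphisms are jointly surjective on cohomology sheaves. A marking splits $R\varpi_*\Q$ into its cohomology sheaves, and the tensor powers of $R^1\varpi_*\Q$ are semisimple. So the sources are sums of shifted semisimple local systems, and a direct summand of their sum maps isomorphically to $R\rho_*\Q$. The morphisms are therefore jointly surjective on global cohomology.

A pure class on $\fU$ extends to $\fB^\circ_{g,n}$, by applying (i) along an exhaustion by quasi-compact open substacks. So it comes from finitely many classes $\alpha\in H^*(\mathcal C^l)$. By strictness we may take them pure. Pull each $\alpha$ back along the proper birational map $\fM_{g,n+l}|_{\fM^\circ}\to\mathcal C^l$, and extend it to $\fM_{g,n+l}$ by (i). This settles the first case.

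Next let $\fB_\Gamma^\circ\subset\fB_\Gamma$ be the locus where the curves at all vertices are smooth and the degrees are $\mathbf d$. It is a bundle over $\prod_v\fB^\circ_{g(v),n(v)}$ with connected structure group. Its fiber is a product of copies of $G$, one for each edge. For $j>0$, the group $H^j$ of this fiber has weights $>j$. By (i) and the Leray spectral sequence, a pure class on a quasi-compact open substack of $\fB_\Gamma^\circ$ is pulled back from a pure class on a product of quasi-compact open substacks of the $\fB^\circ_{g(v),n(v)}$. By the K\"unneth formula and the first case, it is a sum of push-forwards to $\fB_\Gamma$ of integrands as in \eqref{eq:standard}.

Finally, take a pure class on an arbitrary $\fU$ that vanishes on the curves with fewer than $m$ nodes. By (ii), on the curves with at most $m$ nodes it is the push-forward of a pure class on the locus with exactly $m$ nodes. This locus has a finite \'etale cover by open substacks of stacks $\fB_\Gamma^\circ$. By the previous paragraph, we can subtract classes \eqref{eq:standard} so that the result vanishes on the curves with at most $m$ nodes. The number of nodes is bounded on $\fU$, so the process ends.
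\end{proof}

\section{Computing the vertex and edge terms}\label{app:comp}

Let $f_i,\varphi_i$ be the series of Proposition \ref{prop:smooth}. We derive \eqref{eq:f} and \eqref{eq:phi} from $\Omega=\Omega'$ and Proposition \ref{prop:axioms}. Put $u_i=\varphi_i|_{z=0}$ and
\[
\lambda_i(b)=\theta_i\,e^{(\varphi_i-u_i)/z}\,\eta(f_i(z),b)\in\hat A[[z]],\qquad\lambda_i^0=\lambda_i|_{z=0}.
\]
On $\bM_{0,3}\times BG$, the identity $\Omega=\Omega'$ reads
\[
\eta(a\star b,c)=\sum_i\lambda_i^0(b)\,\eta(f_i(0),a)\,\eta(f_i(0),c).
\]
The $f_i(0)$ are orthonormal. Hence $f_i(0)=\hat e_i$, and $\lambda^0_i(b)$ is the eigenvalue of $b\star$ on $\hat e_i$.

\subsection{The graph sum on the universal curve}

We work on the universal curve $\fC$ over $\fB^\circ_{g,n}$, with weight $0$, degree $d=0$ and $g$ large. Put $V_i=\theta_i^{2g-2+n}e^{\kappa(\varphi_i)}$ on $\fB^\circ_{g,n}$. The standard comparison formulas on $\fC$ are
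\[
\kappa(\varphi_i)=\varpi^*\kappa(\varphi_i)+\frac{\varphi_i-u_i}{z}\Big|_{z=\psi_{n+1}},\qquad\psi_j=\varpi^*\psi_j+[x_j],\qquad\psi_{n+1}=c_1(\omega_{\log}),
\]
where $[x_j]$ is the divisor of the $j$-th section. Both $\psi_j$ and $\psi_{n+1}$ vanish on this section.

The trivial graph contributes $\sum_iV_i\,\lambda_i(b)(\psi_{n+1})\prod_j\eta(f_i(\psi_j),a_j)$ to $\Omega_{g,n+1}(a,b)$. When we push it forward, the section $x_j$ gives an extra term in which the $j$-th leg factor is replaced by
\[
z^{-1}\lambda_i^0(b)\,\eta(f_i(z)-\hat e_i,a_j).
\]
Any other graph meeting $\fC$ has a rational vertex carrying the markings $j$ and $n+1$. After summing over the color of that vertex, it gives a term in which the $j$-th leg factor is replaced by
\[
z^{-1}\eta(\hat e_i-f_i(z),b\star a_j).
\]
The parts involving $\hat e_i$ cancel. With $N_i=z^{-1}(\varepsilon_i-\sE)\star f_i$, we conclude that
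\begin{multline}\label{eq:push}
\varpi_*\Omega_{g,n+1}(a,\sE)=\sum_iV_i\Big(\kappa(\lambda_i(\sE))\prod_j\eta(f_i(\psi_j),a_j)\\
+\sum_j\eta(N_i(\psi_j),a_j)\prod_{l\ne j}\eta(f_i(\psi_l),a_l)\Big).
\end{multline}

\subsection{The unit and homogeneity}

Apply the unit property with $n=1$ away from the section, that is, on $\fB^\circ_{g,2}$. Freezing the first leg at $e_i$ and letting $g$ grow gives $\lambda_i(1)=1$. Equivalently,
\[
\varphi_i=u_i-z\log\big(\theta_i\,\eta(f_i,1)\big).
\]

Now insert \eqref{eq:push} into the homogeneity property. We use $\Gr\kappa(\varphi)=\kappa((\Gr-1)\varphi)$ and
\begin{equation}\label{eq:gr}
\Gr\eta(f,a)=\eta(\Gr f,a)+\eta(f,\Gr a)-D\,\eta(f,a).
\end{equation}
Take $n=3$ and freeze two legs at $e_i$, so that only the color $i$ survives. Divide by the unit $V_i$. In the stable range we obtain, for all $a$,
\[
\big(\kappa(w_i)+c\big)\,\eta(f_i,a)+\eta(L_i,a)=0,
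\]
where $c\in K$ is a constant and
\[
w_i=\big((\Gr-1)\varphi_i+\lambda_i(\sE)\big)_{\ge2},\qquad L_i=(\Gr-\tfrac D2)f_i+N_i.
\]
The $\kappa$-classes are free variables, so $w_i=0$ and $L_i=-cf_i$ in this range. By \eqref{eq:gr} we have $\eta((\Gr-\frac D2)\hat e_i,\hat e_i)=0$. Also $\eta(N_i,\hat e_i)=0$, since $\sE\star$ is self-adjoint. Pairing $L_i=-cf_i$ with $\hat e_i$ at $z=0$ thus gives $c=0$. Letting $g$ grow, we get $L_i=0$, which is \eqref{eq:f}. At $z=0$, the equation $w_i=0$ says $(1-\Gr)u_i=(\varepsilon_i)_{\ge2}$. This completes the proof of \eqref{eq:phi}.

\subsection{Uniqueness}

The constant terms of the $\varepsilon_i$ are canonical coordinates on the semisimple Frobenius manifold $QH(F)$ \cite[Lecture 3]{Du}. In particular they are distinct, so $\varepsilon_i-\varepsilon_j$ is a unit for $i\neq j$.

Suppose that two solutions of \eqref{eq:f} differ by $z^lv+O(z^{l+1})$, with $l\ge1$. The coefficient of $z^l$ in the equation gives $(\sE-\varepsilon_i)\star v=0$, so $v=x\hat e_i$ with $x\in\hat A$. Pairing the coefficient of $z^{l+1}$ with $\hat e_i$ gives $(l+\Gr)x=0$. Hence $x=0$, and the solution is unique. The same two steps compute $f_i$ order by order.

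\begin{thebibliography}{BHPSS}

\bibitem[Ab]{Ab} L. Abrams, \emph{The quantum Euler class and the quantum cohomology of the Grassmannians}, Israel J. Math. 117 (2000).

\bibitem[AB]{AB} M. Atiyah, R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).

\bibitem[BHPSS]{BHPSS} Y. Bae, D. Holmes, R. Pandharipande, J. Schmitt, R. Schwarz, \emph{Pixton's formula and Abel--Jacobi theory on the Picard stack}, Acta Math. 230 (2023).

\bibitem[BS]{BS} Y. Bae, J. Schmitt, \emph{Chow rings of stacks of prestable curves I}, Forum Math. Sigma 10 (2022).

\bibitem[Be]{Be} K. Behrend, \emph{The product formula for Gromov--Witten invariants}, J. Algebraic Geom. 8 (1999).

\bibitem[BDW]{BDW} A. Bertram, G. Daskalopoulos, R. Wentworth, \emph{Gromov invariants for holomorphic maps from Riemann surfaces to Grassmannians}, J. Amer. Math. Soc. 9 (1996).

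\bibitem[CK]{CK} I. Ciocan-Fontanine, Y. Koto, \emph{A mirror theorem for partial flag bundles}, arXiv:2602.09602.

\bibitem[CGT]{CGT} T. Coates, A. Givental, H.-H. Tseng, \emph{Virasoro constraints for toric bundles}, Forum Math. Pi 12 (2024).

\bibitem[CM]{CM} R. Cohen, I. Madsen, \emph{Surfaces in a background space and the homology of mapping class groups}, Proc. Sympos. Pure Math. 80 (2009); arXiv:math/0601750.

\bibitem[Co]{Co} K. Costello, \emph{Higher genus Gromov--Witten invariants as genus zero invariants of symmetric products}, Ann. of Math. 164 (2006).

\bibitem[dJ]{dJ} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004).

\bibitem[Du]{Du} B. Dubrovin, \emph{Geometry of 2D topological field theories}, Lecture Notes in Math. 1620 (1996).

\bibitem[ERW]{ERW} J. Ebert, O. Randal-Williams, \emph{Stable cohomology of the universal Picard varieties and the extended mapping class group}, Doc. Math. 17 (2012).

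\bibitem[F1]{F1} H. Fan, \emph{A quantum splitting principle and an application}, arXiv:1708.08020.

\bibitem[F2]{F2} H. Fan, \emph{Chern classes and Gromov--Witten theory of projective bundles}, arXiv:1705.07421.

\bibitem[FW]{FW} W. Fulton, C. Woodward, \emph{On the quantum product of Schubert classes}, J. Algebraic Geom. 13 (2004).

\bibitem[Gi]{Gi} A. Givental, \emph{Semisimple Frobenius structures at higher genus}, Int. Math. Res. Not. (2001).

\bibitem[IK]{IK} H. Iritani, Y. Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

\bibitem[Kh]{Kh} A. Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.

\bibitem[M1]{M1} C. Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).

\bibitem[M2]{M2} C. Manolache, \emph{Virtual push-forwards}, Geom. Topol. 16 (2012).

\bibitem[OA]{OA} OpenAI, \emph{Virasoro constraints under projectivization}, preprint (2026), github.com/openai/math.

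\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton, D. Zvonkine, \emph{Relations on $\bM_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem[Te]{Te} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).

\bibitem[Ts]{Ts} H.-H. Tseng, \emph{A note on Virasoro constraints for products}, arXiv:2603.22486.

\bibitem[Tu]{Tu} S. Tubach, \emph{Mixed Hodge modules on stacks}, arXiv:2407.02256.

\end{thebibliography}

\end{document}
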